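# STABILIZATION AND THE GLOBAL SIGNATURE

Claude

*Autonomous unpublished manuscript*

**Abstract.**

We apply the method by which Karoubi [13] stabilized the Witt group to find the best exponent in Mahé's theorem. On an affine real variety of dimension $d$, singular or not, every locally constant function with values in $2^d\mathbf Z$ is the signature of a symmetric bilinear form, and $2^d$ cannot be lowered. For quasi-projective varieties we obtain $2^{d+1}$. The latter power also kills the Witt ring of a variety without real points, as in Pfister's theorem for function fields.

**1.** A *variety* will be a quasi-projective scheme $X$ over $\mathbf R$, possibly singular, reducible or non reduced. Its Witt ring $W(X)$ is the cokernel of the hyperbolic map $K_0(X)\to GW_0(X)$, where $GW_0(X)$ is the Grothendieck–Witt group of vector bundles with a nondegenerate symmetric bilinear form. Taking the signature at each real point, we get the *global signature*

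$$\operatorname{sign}:W(X)\longrightarrow H^0(X(\mathbf R),\mathbf Z).$$

The basic result about this map answers a question of Knebusch [15]. It is Mahé's theorem [18]: for $X$ affine, the cokernel is killed by a power of 2. Mahé later showed that this power can be bounded in terms of the dimension $d$ alone [19], which raises the problem of the best exponent.

Brumfiel [4] compared $W(X)$ with $KO(X(\mathbf R))$ up to 2-torsion. Karoubi, Schlichting and Weibel [14] made this comparison quantitative, and so improved Mahé's bounds. To our knowledge, a bound as small as $2^{d+1}$ has been obtained only for the *unramified* Witt group of a smooth variety (see Monnier [20], Jacobson [12] and Lerbet [16]). By purity [3], this covers $W(X)$ when $X$ is smooth and $d\le 3$.

**2.** The reason to expect such a bound comes from fields. Let $K/\mathbf R$ have transcendence degree at most $d$, and let $I(K)$ be the fundamental ideal of $W(K)$. Since $I^{d+1}(K(\sqrt{-1}))=0$, it is known [8, §35] that

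$$2: I^n(K)\longrightarrow I^{n+1}(K)\quad\text{is bijective for } n>d. \tag{1}$$

There are two difficulties in passing from fields to varieties. Witt groups do not satisfy excision, so singular varieties are not controlled by smooth ones. Moreover, even on a smooth variety, each obstruction to gluing local forms might cost a new power of 2.

Following Thomason [24], Karoubi [13] replaces the Witt groups by their limit $\mathcal W$ along a Bott element. This limit has the missing descent properties, and he identifies cases where it is reached at a finite stage. We use this procedure twice. Karoubi's own stabilization removes the first difficulty. For the second, we stabilize along the class $\rho$ of $-1$, which gives a topological theory. On $\mathcal W$ itself, $\rho$ acts as 2, and the limit is in general never reached. We therefore construct a theory $F$ on which $\rho$ acts as the map (1) in every degree. For this theory the limit is reached after $d+1$ steps.

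**3. THEOREM.** *Let $X$ be a variety of dimension at most $d$, and let $f:X(\mathbf R)\to\mathbf Z$ be locally constant.*

**a) Affine varieties.** *If $X$ is affine, then $2^df$ belongs to the image of the global signature.*

**b) Arbitrary varieties.** *In all cases, $2^{d+1}f$ belongs to this image.*

**c) Torsion.** *Let $e$ be the product, for $j\ge1$, of the exponents of the torsion subgroups of $H^{4j}(X(\mathbf R),\mathbf Z)$. Then $2^{d+1}e$ kills the torsion subgroup of $W(X)$. If $X(\mathbf R)$ is empty, then $2^{d+1}W(X)=0$.*

**d) Optimality.** *Let $X=\mathbf G_m^d$ and let $f$ be the characteristic function of the positive orthant. If $mf$ is a signature, then $2^d$ divides $m$.*

*Proof.* We begin with d). Pull the form back to $K=\mathbf R((t_1))\cdots((t_d))$. This field has $2^d$ orderings, one over each orthant, so the sum of the $2^d$ signatures is $m$. Each square class of $K$ contains a monomial with coefficient $\pm1$, and the sum of the signs of such a monomial is $0$ or $\pm2^d$. We conclude by diagonalizing the form.

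Parts b) and c) are consequences of the next theorem. Indeed, the map $\Lambda^0(X(\mathbf R))\to H^0(X(\mathbf R),\mathbf Z)$ appearing there is onto, since on each component we may take a class coming from a point. This gives b).

The space $X(\mathbf R)$ has the homotopy type of a finite complex. Its Atiyah–Hirzebruch spectral sequence for $\Lambda$ has the terms $H^{4j}(X(\mathbf R),\mathbf Z)$ in total degree 0, and its differentials take torsion values. Hence $e$ kills the torsion of $\Lambda^0(X(\mathbf R))$, a group which is zero if $X(\mathbf R)$ is empty. This gives c).

Part a) is proved in §13.

**4. THEOREM.** *There is a topological spectrum $\Lambda$, with $\pi_i\Lambda=\mathbf Z$ for $i=0,4,8,\dots$ and $\pi_i\Lambda=0$ otherwise, and a natural homomorphism*

$$\sigma:W(X)\longrightarrow\Lambda^0(X(\mathbf R)),$$

*whose composite with the map to $H^0(X(\mathbf R),\mathbf Z)$ is the global signature. If $\dim X\le d$, the kernel and the cokernel of $\sigma$ are killed by $2^{d+1}$.*

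The proof is given in §12.

**5.** We work in the stable motivic homotopy category over $\mathbf R$. We write $G\{n\}=\mathbf G_m^{\wedge n}\wedge G$. For a variety $a:X\to\operatorname{Spec}\mathbf R$ we put $G^j(X)=[\mathbf 1_X,\Sigma^ja^*G]$. These groups commute with filtered colimits in $G$, and they satisfy cdh descent [6]. By resolution of singularities, a theory with cdh descent is determined by its restriction to smooth varieties.

We denote by $\pi_i(G)_n$ the Nisnevich sheaf associated with $U\mapsto G\{n\}^{-i}(U)$ on smooth varieties. We say that $G$ is *$m$-connective* if $\pi_i(G)_*=0$ for $i<m$. The following known results will be used.

**(A)** (Morel [21]). Connectivity defines a t-structure, which is preserved by the twists $\{n\}$. The sheaves $\pi_i(G)_n$ have Gersten resolutions. There are natural maps $\eta:G\{1\}\to G$ and $\rho=-[-1]:G\to G\{1\}$, with

$$\eta\rho=\rho\eta=1-\langle-1\rangle,\qquad (1+\langle-1\rangle)\eta=0,\qquad(1+\langle-1\rangle)\rho=0 .$$

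The heart contains an object $\mathbf W$, equal to the Witt sheaf in every weight. It also contains a subobject $\mathbf I$ of $\mathbf W$, equal in weight $n$ to the $n$-th power of the fundamental ideal (the whole Witt sheaf if $n\le0$). On $\mathbf I$, the map $\eta$ is the inclusion and $\rho$ is multiplication by 2.

**(B)** We write $f_nG\to G$ for the $n$-effective cover, and $s_nG=f_nG/f_{n+1}G$. A map to $G$ from an $n$-effective spectrum lifts uniquely to $f_nG$. The functor $f_n$ preserves colimits, and $f_{n+1}(G\{1\})=(f_nG)\{1\}$.

The sheaves $\pi_*(-)_0$ agree on $G$ and $f_0G$, and they detect equivalences between effective spectra. If $\pi_i(G)_0=0$ for $i<m$, then $f_0G$ is $m$-connective [1, Prop. 4]. Finally, $s_0\mathbf 1=H\mathbf Z$ and $s_0KGL=H\mathbf Z$ [17].

**(C)** Put $M=H\mathbf Z/2$. For a field $K$, the group $\pi_i(M)_n(K)$ is $H^{n-i}_{\text{ét}}(K,\mathbf Z/2)$ if $i\ge0$, and is zero if $i<0$ (Voevodsky [25]). Put $M_W=f_0\mathbf W$ and $T=\Sigma M\{-1\}$. Bachmann's computation [1, Thm. 17] gives cofibre sequences

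$$T\longrightarrow M_W\longrightarrow\mathbf I,\qquad\qquad \mathbf I\{1\}\longrightarrow M_W\longrightarrow M. \tag{2}$$

On $\pi_0$, the map $M_W\to\mathbf W$ is the inclusion of $\mathbf I$. Note that $T$ is 1-connective and $(-1)$-effective, and that $\pi_*(T)_0=0$.

**(D)** Let $G[\rho^{-1}]$ be the limit of the inductive system $G\to G\{1\}\to G\{2\}\to\cdots$. Then $G[\rho^{-1}]^*(X)$ is, naturally in $X$ and $G$, the cohomology of $X(\mathbf R)$ with coefficients in a topological spectrum. The homotopy groups of this spectrum are $\varinjlim_n\pi_i(G)_n(\mathbf R)$. This is Bachmann's theorem [2, Thm. 35], together with the usual comparison of $X(\mathbf R)$ with the real spectrum of $X$.

**(E)** On smooth varieties, hermitian K-theory is represented by a spectrum $KQ$, and the stabilized Witt groups by $KW=KQ[\eta^{-1}]$ ([11], [13, Thm. 4]). We have $\Sigma^4KW\simeq KW$. Moreover $\pi_i(KW)=\mathbf W$ if 4 divides $i$, and $\pi_i(KW)=0$ otherwise. There is a cofibre sequence

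$$KQ\{1\}\xrightarrow{\ \eta\ }KQ\xrightarrow{\ \phi\ }KGL, \tag{3}$$

in which $\phi$ is the forgetful map. Its boundary is the hyperbolic map, up to the periodicity $\Sigma KGL\{1\}\simeq KGL$ ([22, §3], [23, Thm. 6.1]).

**6. LEMMA.** *Let $G$ be a motivic spectrum and let $\dim X\le d$.*

**a)** *If the sheaves $\pi_*(G)_0$ vanish on all finitely generated fields of transcendence degree at most $d$ over $\mathbf R$, then $G^*(X)=0$.*

**b)** *If $\pi_i(G)_0=0$ for $i<m$, then $G^j(X)=0$ for $j>d-m$. The same is true with supports in a closed subset.*

**c)** *If $\pi_i(G)_0=0$ for $i\ge0$, then $G^j(X)=0$ for $j\le0$.*

*Proof.* For smooth $X$ we use the spectral sequence $H^p(X,\pi_q(G)_0)\Rightarrow G^{p-q}(X)$. By the Gersten resolutions, the sheaves inject into their generic stalks, and their cohomology, with or without supports, vanishes for $p>d$. The three assertions follow.

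In general we may assume $X$ reduced. Choose a resolution $X'\to X$ and a nowhere dense closed subset $Z$ outside which it is an isomorphism, such that the inverse image $Z'$ of $Z$ is nowhere dense. By cdh descent we have an exact sequence

$$G^{j-1}(Z')\longrightarrow G^j(X)\longrightarrow G^j(X')\oplus G^j(Z),$$

and likewise with supports. Since $Z$ and $Z'$ have dimension at most $d-1$, we conclude by induction on $d$. ∎

**7.** Let $kw$ be the 0-connective cover of $KW$, and put $E=f_0kw$. Then $E$ is 0-connective by (B), and (E) gives a cofibre sequence

$$\Sigma^4E\xrightarrow{\ v\ }E\longrightarrow M_W. \tag{4}$$

In particular $\pi_0E=\mathbf I$. Thus $E$ is built from the layers $\Sigma^{4j}M_W$. By (2), each layer differs from $\Sigma^{4j}\mathbf I$ by a copy of $T$. The main point is that all these copies can be removed at once.

**THEOREM.** *The map $E\to KW$ factors through a $(-1)$-effective spectrum $F$ such that $\pi_iF=\mathbf I$ for $i=0,4,8,\dots$ and $\pi_iF=0$ otherwise. The map $E\to F$ is an isomorphism on $\pi_0$, and for every variety $X$ we have*

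$$E^0(X)\cong F^0(X)\cong KW^0(X).$$

*Proof.* We first show that $s_0kw\to s_0\mathbf W$ has a section. Since $\eta$ is invertible on $\mathbf W$, the map $f_1\mathbf W\to f_0\mathbf W$ may be identified with $\eta:M_W\{1\}\to M_W$. Its cofibre is $s_0\mathbf W$.

By (2), the only nonzero homotopy sheaf of $M_W$ in weight 0 is the Witt sheaf, in degree 0. In weight 1 we find the fundamental ideal in degree 0, and the constant sheaf $\mathbf Z/2$ in degree 1. Hence $\pi_i(s_0\mathbf W)_0$ is the constant sheaf $\mathbf Z/2$ for $i=0,2$, and is zero otherwise.

In the same way, $s_0kw$ is the cofibre of $\eta:E\{1\}\to E$, so it is 0-connective. It follows from (4) that $s_0kw\to s_0\mathbf W$ is an isomorphism on $\pi_i$ for $i\le3$.

For $i=0,2$, let $\Sigma^i\mathbf 1\to s_0kw$ be the generator, which has order 2. There are no nonzero maps from a 1-effective spectrum to $s_0kw$. So the generator extends uniquely to $\Sigma^is_0\mathbf 1=\Sigma^iH\mathbf Z$. By uniqueness this extension has order 2, and it extends further to $\Sigma^iM$. The composite

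$$M\vee\Sigma^2M\longrightarrow s_0kw\longrightarrow s_0\mathbf W$$

is a map of effective spectra which is bijective on $\pi_*(-)_0$. It is therefore an equivalence, and we have our section. As $\eta$ is invertible on $kw$ and on $\mathbf W$, twisting by $\{-1\}$ gives a section of $s_{-1}kw\to s_{-1}\mathbf W$.

We now lift $T\to M_W$ to $E$. Consider the map of cofibre sequences

$$\begin{array}{ccccc}
\Sigma^{-1}s_{-1}kw&\longrightarrow&E&\longrightarrow&f_{-1}kw\\
\downarrow&&\downarrow&&\downarrow\\
\Sigma^{-1}s_{-1}\mathbf W&\longrightarrow&M_W&\longrightarrow&f_{-1}\mathbf W .
\end{array}$$

Since $T$ is $(-1)$-effective and 1-connective, we have $[T,f_{-1}\mathbf W]=[T,\mathbf W]=0$. So $T\to M_W$ factors through $\Sigma^{-1}s_{-1}\mathbf W$. Using the section, we get a lift $\theta:T\to E$ whose composite with $E\to kw$ is zero.

Put $J=\bigvee_{j\ge0}\Sigma^{4j}T$. We map $J$ to $E$ by $v^j\circ\Sigma^{4j}\theta$ on the $j$-th summand, and we define $F$ to be the cofibre. It is 0-connective and $(-1)$-effective. The composite $J\to E\to kw$ is zero, because $v$ is obtained by applying $f_0$ to a map $\Sigma^4kw\to kw$. We fix an extension $F\to kw$.

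The split cofibre sequence $\Sigma^4J\to J\to T$ maps to (4), and the map induced on the last terms is the one in (2). Passing to cofibres, we obtain a cofibre sequence

$$\Sigma^4F\longrightarrow F\longrightarrow\mathbf I ,$$

which determines the homotopy sheaves of $F$.

Finally, the maps $E\to F$ and $E\to kw$ are bijective on $\pi_*(-)_0$. By Lemma 6a, they are bijective on the cohomology of every variety. By Lemma 6c, applied to $KW/kw$, we have $kw^0(X)=KW^0(X)$. ∎

**8. THEOREM.** *Let $\dim X\le d$.*

**a) Stable range.** *For $n>d$, the map $\rho:F\{n\}^*(X)\to F\{n+1\}^*(X)$ is bijective.*

**b) Affine stable range.** *If $X$ is affine and $n\ge d$, the map $\rho:E\{n\}^0(X)\to E\{n+1\}^0(X)$ is onto.*

*Proof.* For a fixed $n$, let $C(G)$ be the cofibre of $\rho:G\{n\}\to G\{n+1\}$. In case a), the spectrum $C(F)$ satisfies the hypothesis of Lemma 6a, by (1) and §7. This proves a).

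For b), we must show that $C(E)^0(X)=0$. By Lemma 6b, we have $C(\Sigma^{4j}E)^0(X)=0$ when $4j>d$. In view of (4), it is enough to prove that $C(M_W)^i(X)=0$ for all $i\ge0$.

Since $n+1>d$, statement (1) and Lemma 6a give $C(\mathbf I\{1\})^*(X)=0$. By (2), we may therefore replace $M_W$ by $M$.

Next, let $M_{\text{ét}}$ be the spectrum representing étale cohomology mod 2. By cdh descent, $M_{\text{ét}}\{n\}^i(Y)=H^{n+i}(Y)$ for all varieties $Y$, where $H^*$ stands for $H^*_{\text{ét}}(-,\mathbf Z/2)$. The double cover $Y_{\mathbf C}\to Y$ gives an exact sequence

$$H^{q-1}(Y)\xrightarrow{\ \rho\ }H^q(Y)\longrightarrow H^q(Y_{\mathbf C})\longrightarrow H^q(Y)\xrightarrow{\ \rho\ }H^{q+1}(Y). \tag{5}$$

For $q>d$, the middle group vanishes in two cases: when $Y$ is the spectrum of a field $K$ of transcendence degree at most $d$, and when $Y=X$, by Artin's vanishing theorem for affine varieties.

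Let $Q$ be the cofibre of $M\to M_{\text{ét}}$. By (C), the group $\pi_i(Q)_n(K)$ is $H^{n-i}(K)$ for $i<0$, and is zero otherwise. For $i<0$ we have $n-i>d$, so (5) shows that $\rho:\pi_i(Q)_n(K)\to\pi_i(Q)_{n+1}(K)$ is bijective. Thus $C(Q)^*(X)=0$ by Lemma 6a, and we may replace $M$ by $M_{\text{ét}}$.

Finally, put $q=n+i+1>d$. The group $C(M_{\text{ét}})^i(X)$ is an extension of the kernel of $\rho$ on $H^q(X)$ by $H^q(X)/\rho H^{q-1}(X)$. Both vanish, by (5). ∎

**9.** It remains to pass from classes in $KW^0(X)$ to actual forms. For smooth $X$ the two notions agree. For singular $X$ we rely on the descent properties of Karoubi's theory.

Let $\mathbb K$ and $\mathbb{GW}$ be the nonconnective spectra of algebraic and hermitian K-theory, and let $\mathbb L$ be the stabilization of $\mathbb{GW}$, whose homotopy groups are the groups $\mathcal W_*$. We have $\pi_0\mathbb{GW}(X)=GW_0(X)$. There is a fibre sequence

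$$\mathbb K(X)_{hC_2}\longrightarrow\mathbb{GW}(X)\longrightarrow\mathbb L(X).$$

Its first arrow is induced by the hyperbolic functor, and the composite of this arrow with the forgetful map is the norm [23, §§7–9].

Schlichting has shown that $\mathbb L$ satisfies cdh descent in characteristic 0 (see [13, §7]). This follows from the criterion [7, Thm. 3.12]: excision and invariance under nilpotent extensions are Theorems 3 and 6 of [13], while Nisnevich descent and descent for regular blow-ups are in [23, §9].

The cdh sheafification of $\mathbb K$ is homotopy K-theory $KH$ [10]. The fibre $N$ of $\mathbb K(X)\to KH(X)$ has uniquely divisible homotopy groups [26]. Let us sheafify the sequence above. The sheafification of $\mathbb{GW}$ agrees with $\mathbb{GW}$ on smooth varieties, so it is the theory represented by $KQ$. We thus get $KW^0(X)=\mathcal W_0(X)$, together with a commutative diagram with exact rows

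$$\begin{array}{ccccccc}
\pi_0(N_{hC_2})&\longrightarrow&GW_0(X)&\longrightarrow&KQ^0(X)&\longrightarrow&\pi_{-1}(N_{hC_2})\\
\downarrow&&\downarrow&&\downarrow\phi&&\downarrow\\
\pi_0N&\longrightarrow&K_0(X)&\longrightarrow&KH_0(X)&\longrightarrow&\pi_{-1}N .
\end{array}$$

Since $N$ is rational, the norm on the right is injective, and $\pi_0(N_{hC_2})$ is a quotient of $\pi_0N$. This has two consequences.

**(i)** A class $y\in KQ^0(X)$ comes from $GW_0(X)$ as soon as $\phi(y)$ comes from $K_0(X)$.

**(ii)** The kernel of $GW_0(X)\to KQ^0(X)$ consists of hyperbolic classes.

**10. LEMMA.** *The spectrum $f_dKGL$ is $d$-connective. If $\dim X\le d$, the image of $(f_dKGL)^0(X)$ in $KH_0(X)$ is contained in the image of $K_0(X)$.*

*Proof.* Put $G=f_dKGL$. By periodicity, $G=\Sigma^d(f_0KGL)\{d\}$. The spectrum $f_0KGL$ is 0-connective by (B), since smooth varieties have no negative K-groups. This proves the first assertion.

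Let $\bar X$ be a projective closure of $X$. Choose an affine open subset $U$ of $X$, possibly empty, such that $U_{\rm red}$ is smooth of pure dimension $d$ and $Z=\bar X-U$ has dimension less than $d$. By Lemma 6b, the group $G^0(Z)$ vanishes, and so does $G^1(\bar X)$ with supports in $\bar X-X$. Hence both maps

$$G^0(\bar X,Z)\longrightarrow G^0(\bar X)\longrightarrow G^0(X)$$

are onto.

As $f_{d+1}KGL$ is $(d+1)$-connective, Lemma 6b also shows that passing from $G$ to $s_dKGL$ changes neither $G^0(\bar X,Z)$ nor the groups $G^0$ with supports in a closed point. Therefore $G^0(\bar X,Z)$ is the motivic cohomology group with compact supports $H^{2d}_c(U_{\rm red},\mathbf Z(d))$. By the duality theorem of Friedlander and Voevodsky [9, §8], this is the Suslin homology group $H_0(U_{\rm red},\mathbf Z)$, which is generated by closed points. So $G^0(X)$ is generated by classes each supported at a closed point $x$ of $U$.

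The image of such a class in $KH_0(X)$ comes from

$$KH_0(X\text{ on }x)=K_0(U_{\rm red}\text{ on }x).$$

Since $U_{\rm red}$ is smooth and affine, its inclusion in $U$ has a retraction. Consequently $K_0(X\text{ on }x)=K_0(U\text{ on }x)$ maps onto the displayed group, and the lemma follows. ∎

**11. THEOREM.** *Let $\dim X\le d$.*

**a) Existence of forms.** *The image of $(f_dKW)^0(X)$ in $KW^0(X)$ is contained in the image of $W(X)$.*

**b) Hyperbolicity.** *Let $w\in GW_0(X)$. Assume that its image in $KQ^0(X)$ lifts to a class in $(f_dKQ)^0(X)$ which vanishes in $(f_dKW)^0(X)$. Then $w$ is zero in $W(X)$.*

*Proof.* Let $P$ be the cofibre of $KQ\to KW$. By (3), it has an exhaustive increasing filtration with quotients $KGL\{-m\}\simeq\Sigma^mKGL$, for $m\ge1$. Thus $f_dP$ is filtered with quotients $\Sigma^mf_dKGL$, which are $(d+m)$-connective. By Lemma 6b, we have $(f_dP)^0(X)=0$, and the map $(f_dKGL)^0(X)\to(f_dP)^{-1}(X)$ is onto.

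In case a), the given class therefore lifts to $(f_dKQ)^0(X)$. Let $y$ be the image of this lift in $KQ^0(X)$. Then $\phi(y)$ comes from $(f_dKGL)^0(X)$, hence from $K_0(X)$ by Lemma 10. We conclude by (i).

In case b), the given lift comes from $(f_dP)^{-1}(X)$, hence from $(f_dKGL)^0(X)$ through the hyperbolic map. By Lemma 10, there is $z\in K_0(X)$ whose hyperbolic class has the same image as $w$ in $KQ^0(X)$. We conclude by (ii). ∎

**12.** *Proof of Theorem 4.* Let $\Lambda$ be the topological spectrum attached to $F$ by (D). The group $\varinjlim(I^n(\mathbf R),2)$ is $\mathbf Z$, generated by $1\in W(\mathbf R)$. So $\Lambda$ has the stated homotopy groups. We define $\sigma$ as the composite

$$W(X)\longrightarrow KW^0(X)=F^0(X)\longrightarrow F[\rho^{-1}]^0(X)=\Lambda^0(X(\mathbf R)).$$

Restricting to real points, we see that $\sigma$ refines the global signature.

Put $n=d+1$. By Theorem 8a, we have

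$$F\{n\}^0(X)\cong\Lambda^0(X(\mathbf R)). \tag{6}$$

As $F\{n\}$ is $d$-effective, the composite of $\eta^n:F\{n\}\to F$ with $F\to KW$ lifts uniquely to a map $\gamma:F\{n\}\to f_dKW$.

Let $x$ belong to the group (6). By Theorem 11a, applied to $\gamma(x)$, the class $\eta^nx\in F^0(X)$ comes from some $q\in W(X)$. Under (6), we have $\sigma(q)=\rho^n\eta^nx$. This equals $2^nx$, because $\langle-1\rangle=-1$ once $\rho$ is inverted. Hence $2^n$ kills the cokernel.

Now let $q\in W(X)$ satisfy $\sigma(q)=0$, and represent it by $w\in GW_0(X)$. Let $y$ be the class of $w$ in $KQ^0(X)=(f_0KQ)^0(X)$, and let $x$ be its class in $KW^0(X)=E^0(X)$. By (6), the image of $\rho^nx$ in $F\{n\}^0(X)$ is zero.

For any spectrum $G$, the map $\eta^n:(f_0G)\{n\}\to G$ lifts uniquely, and naturally in $G$, to a map $\alpha:(f_0G)\{n\}\to f_dG$. The class $\alpha(\rho^ny)\in(f_dKQ)^0(X)$ lifts the image of $(1-\langle-1\rangle)^nw$ in $KQ^0(X)$.

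By naturality, the image of $\alpha(\rho^ny)$ in $(f_dKW)^0(X)$ is the image of $\rho^nx$ under

$$E\{n\}\longrightarrow(f_0KW)\{n\}\xrightarrow{\ \alpha\ }f_dKW .$$

By uniqueness of lifts, this composite is also $E\{n\}\to F\{n\}\xrightarrow{\gamma}f_dKW$. The image in question is therefore zero. Theorem 11b now shows that $2^nq=(1-\langle-1\rangle)^nq$ vanishes in $W(X)$. ∎

**13.** *Proof of Theorem 3a.* Since $\pi_0E=\mathbf I$, we have $E[\rho^{-1}]^0(\operatorname{Spec}\mathbf R)=\varinjlim(I^n(\mathbf R),2)=\mathbf Z$. By (D), there is a class in $E[\rho^{-1}]^0(X)$ whose value at each real point $p$ is $f(p)$: on each component of $X(\mathbf R)$ we pull back the required integer from a point.

By Theorem 8b, this class comes from some $x\in E\{d\}^0(X)$. The transition maps $2:I^n(\mathbf R)\to I^{n+1}(\mathbf R)$ are bijective. So the value of $x$ at $p$ is $2^df(p)$ in $I^d(\mathbf R)=2^d\mathbf Z$, and the image of $\eta^dx$ in $KW^0(X)$ has the value $2^df(p)$ in $W(\mathbf R)$.

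The spectrum $E\{d\}$ is $d$-effective, so this image comes from $(f_dKW)^0(X)$. By Theorem 11a, it is the class of an element of $W(X)$. The signature of this element is $2^df$. ∎

**14. Remark.** For affine varieties, parts a) and d) of Theorem 3 solve the problem completely. For the class of all quasi-projective varieties of dimension $d$, they show together with b) that the best exponent is $2^d$ or $2^{d+1}$. We do not decide which. Artin's vanishing theorem, used in Theorem 8b, is no longer available in that case.

**15. Credits.** The use of (1) for signatures, at the level of sheaves, is that of Jacobson [12]. The topological nature of the limit along $\rho$ is Bachmann's theorem [2]. The splitting of the slices in §7, and the cancellation of half of their summands, were found by Röndigs and Østvær [22] in their spectral sequence for $KW$. The spectrum $F$ carries out that cancellation before homotopy groups are taken. A stable range like that of Theorem 8b is known for motivic cohomology of smooth real varieties, by work of Heller and Voineagu [5].
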